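# A Deligne theorem for elliptic arrangements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an elliptic arrangement has aspherical complement whenever the periodic real arrangements obtained from it by projecting and slicing are products of simplicial ones. For central arrangements this is a finite condition on the associated toric arrangement. The theorem covers the elliptic reflection arrangements of all Weyl types and all their strata. The proof builds a Garside category by rotating the elliptic curve. An example shows that it is not enough for the associated toric arrangement to be simplicial.

## 1. Introduction

### 1.1. Background

Deligne proved that the complexification of a finite simplicial arrangement has aspherical complement [De]. Paolini and Salvetti settled the case of affine reflection arrangements [PS], building on McCammond and Sulway [MS]. Goldman and Huang found further affine examples [GH], and the K(π,1) conjecture for all Artin groups was proved recently [OA]. All these results concern complexified real arrangements.

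An elliptic arrangement lifts to a doubly periodic arrangement of complex hyperplanes, which is not complexified. Delucchi and Pagaria [DP] constructed a finite model for its complement and a presentation of the fundamental group. It is natural to ask when their model is a classifying space. It is one for supersolvable arrangements [BD], and for the root systems of types A and C [DA]. Families of non-aspherical examples appear in [CHQY]. We know of no earlier counterpart of Deligne's criterion.

### 1.2. Subject and results of this paper

Every rational direction in the elliptic curve gives a periodic real arrangement by projection, called a *shadow*. It gives further ones in the fibres, called *slices*. We call an elliptic arrangement *simplicial* if all its shadows and slices are products of arrangements whose chambers are simplices (Definition 2.1).

**Theorem 1.1.** *The complement of a simplicial elliptic arrangement is aspherical.*

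For a central arrangement the hypothesis only involves the toric data.

**Corollary 1.2.** *Let $a_1,\dots,a_m\in\mathbb Z^d$ be nonzero vectors spanning $\mathbb R^d$. Suppose that for every $p\in\mathbb R^d$ the arrangement*
$$\mathscr A_p=\{\,a_j\cdot x=k \;:\; k\in\mathbb Z,\ a_j\cdot p\in\mathbb Z\,\}$$
*is, modulo its lineality space, a product of arrangements whose chambers are simplices. Then $\{z\in\mathbb E^d: a_j\cdot z\ne0\text{ for all }j\}$ is aspherical.*

**Corollary 1.3.** *The elliptic arrangement of any crystallographic root system has aspherical complement. So does its restriction to any layer, that is, to any connected component of an intersection of its members.*

Up to coverings and $\mathbb C^*$-bundles, the first spaces in Corollary 1.3 are those whose fundamental groups are the double affine Artin groups. Whenever Theorem 1.1 applies to an arrangement considered in [DP], the complex constructed there is a finite classifying space.

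The proof has two parts.

- We define a set of "generalized chambers" of all rational slopes, ordered by rotation, and prove that each half-turn interval has meets. This gives an aspherical complex.
- We show that the homotopy groups of the complement inject into those of this complex.

Several ingredients have earlier sources. Ordering by rotation is familiar from Bridgeland's stability conditions [Br]. For affine Weyl groups, the sign vectors of our toric objects are biclosed sets, whose lattice property was conjectured by Dyer and proved by Barkley and Speyer [BS]. Letting the factors of a reducible slice rotate independently is inspired by the factored translations of [MS]. Lemma 2.5 is a form of an argument of Björner, Edelman and Ziegler [BEZ].

The criterion is sufficient but not necessary, as supersolvable arrangements show. We do not treat non-torsion translations or equations involving complex multiplication.

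### 1.3. Structure of the paper

Section 2 fixes the setting, and Section 3 constructs the combinatorial model. Section 4 proves that meets exist. Section 5 proves Theorem 1.1. Section 6 treats the Coxeter case and gives a non-example. The input from Garside theory is collected in the Appendix.

## 2. Arrangements

Let $\mathbb E=\mathbb C/\Lambda$ and $V=\mathbb R^d$. An *elliptic arrangement* consists of hypersurfaces $\{a_j\cdot z=c_j\}\subset\mathbb E^d$. Here the $a_j$ are nonzero integer vectors spanning $V$, and the $c_j$ are torsion points.

Choose one integral linear form $\alpha$ for each direction among the $a_j$. The arrangement lifts to the hyperplanes $\alpha(z)=q$ in $V_{\mathbb C}$. For each $\alpha$, the point $q$ runs over a discrete periodic subset of $\mathbb Q\Lambda$. We call $(\alpha,q)$ a *puncture*, denote it by $q$, and put $\ell_q(z)=\alpha(z)-q$. The complement $M\subset V_{\mathbb C}$ of these hyperplanes covers the complement in $\mathbb E^d$.

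Angles are measured in units of $\pi$. Put
$$\xi_\theta(u)=\operatorname{Im}(e^{-i\pi\theta}u),\qquad \eta_\theta(u)=\operatorname{Re}(e^{-i\pi\theta}u),$$
and extend both to maps $V_{\mathbb C}\to V$. Call $\theta$ *rational* if $\xi_\theta$ kills a nonzero element of $\Lambda$. A *slope* is a rational $\nu\in[0,1)$.

A *row* of slope $\nu$ consists of a form $\alpha$ and a line $\{\xi_\nu=c\}\subset\mathbb C$ containing a puncture of $\alpha$. We use $\eta_\nu$ as coordinate on it. Its punctures form a periodic set, whose complementary intervals are its *gaps*. Each puncture lies on exactly one row of each slope.

**Definition 2.1.** The *shadow* $\mathscr S_\nu$ is the arrangement in $V$ with one hyperplane $\{\alpha=c\}$ for each row of slope $\nu$. A row *passes through* a face $F$ of $\mathscr S_\nu$ if its hyperplane contains $F$.

The *slice* at $F$ consists of the hyperplanes $\{\alpha=\eta_\nu(q)\}$, for $q$ on the rows through $F$, taken modulo its lineality space. The *components* of an arrangement are its irreducible factors.

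The elliptic arrangement is *simplicial* if all chambers of all components of all shadows and slices are simplices.

**Remark 2.2.** Suppose all $c_j=0$. Choose a basis of $\Lambda$ adapted to $\nu$. Then $\mathscr S_\nu$ becomes $\mathscr A_0$, and each slice becomes a translate of some $\mathscr A_p$. So Corollary 1.2 follows from Theorem 1.1.

Until Section 6 the arrangement is simplicial. If the set of forms is reducible, then $M$ is a product. If $d=1$, then $M$ is a punctured plane. So we assume that the shadows are irreducible and $d\ge2$.

A *toric system* is a component of a slice, together with its finitely many rows. Its *fan* is the central arrangement defined by the forms of these rows. The fan is a factor of the link of a face in a shadow, so it is simplicial and irreducible.

For a nonzero face $G$ of the fan, the rows *through* $G$ are those whose form vanishes on $G$. They define the *slice at $G$*. This is again a slice of the elliptic arrangement, so its components are toric systems of smaller dimension.

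A *frame* is a shadow or the fan of a toric system. Its hyperplanes are identified with rows. Faces of a fan are always nonzero, and its rays are called vertices.

Let $K$ be a chamber of a frame. For a vertex $u$ of $K$, let $r_u$ be the opposite wall. The *diagram* of $K$ joins $u$ and $u'$ if $r_u\cap r_{u'}$ lies on a third hyperplane.

**Lemma 2.3.** *The diagram of $K$ is connected. For a face $F\le K$, the components of the slice at $F$ correspond to the components of the diagram with the vertices of $F$ deleted. The walls of $K$ in a component give a basis of its space of linear forms.*

*Proof.* Consider a simplicial arrangement that is central, or periodic of dimension at least two. Suppose the walls of a chamber split into sets $I,J$ with no edge between them. Crossing a wall $h\in I$ keeps the walls in $J$. It replaces every other $h'\in I$ by a hyperplane through $h\cap h'$.

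We check that no edge between the two sets appears. Take $h,h'\in I$ and $j\in J$. Suppose first that they have no common point. Then we are in the periodic plane, and the chamber across $j$ would be a triangle with the same three sides, which is absurd.

Otherwise, consider the spherical line arrangement at their intersection. The chamber across $j$ again has walls $h,h',j$. So the lune between $h$ and $h'$ is cut only by $j$, at double points. Hence every line other than $j$ passes through $h\cap h'$, and $j$ has only double points, as required.

It follows that every hyperplane has its equation in the span of $I$ or in the span of $J$. A central arrangement is then a product. For a periodic one this is impossible, since each of the two families has a common point. Apply this to the frame and to the link of $F$. ∎

**Lemma 2.4.** *Let $F\le K$, and let $(F_j)$ be a family of faces of $F$. Call a component of the slice at $F_j$ absorbing if it contains $r_u$ for some vertex $u$ of $F$. Then either the $F_j$ have a common vertex, or every wall of $K$ lies in an absorbing component.*

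*Proof.* Let $I$ be the set of vertices $u$ for which $r_u$ lies in an absorbing component. A vertex of $F$ outside $I$ belongs to every $F_j$. So we are done if $I$ is empty or is everything. Otherwise some $u\notin I$ is adjacent to an absorbing component at some $F_j$. Then $u$ is a vertex of that $F_j$, hence of $F$. ∎

Now let $C$ be a chamber of a toric system of dimension at least two. Write $S(C,D)$ for the set of hyperplanes separating $C$ from a chamber $D$. Call a set $R$ of hyperplanes *closed* if the following holds: whenever two members of $R$ bound the sector containing $C$ around a flat of codimension two, all hyperplanes through that flat belong to $R$. Order
$$\mathcal X(R)=\{D: S(C,D)\subseteq R\}$$
by inclusion of the sets $S(C,D)$.

**Lemma 2.5.** *If $R$ is closed, any maximal element $D_0$ of $\mathcal X(R)$ is its greatest element.*

*Proof.* We show that for $E\le D_0$, every $E'\ge E$ in $\mathcal X(R)$ is below $D_0$. We use induction on $|S(E,D_0)|$, the case $E=D_0$ being clear.

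Let $E_1\le D_0$ and $E_2\le E'$ be upper neighbours of $E$. If they differ, the two corresponding walls of the simplex $E$ meet in a face. The chamber opposite to $E$ at that face lies in $\mathcal X(R)$ and is above both. By induction applied to $E_1$, it is below $D_0$. So $E_2\le D_0$ in any case, and induction applies to $E_2$. ∎

## 3. A combinatorial model

### 3.1. States of a row

A *state* of a row is one of the following:

- a pair $(g,k)$, with $g$ a gap and $k\in\mathbb Z$;
- a pair $(s,k)$, with $s=\pm$ and $k\in\frac12+\mathbb Z$.

The number $k$ is the *height* of the state. The map $\Delta$ raises heights by one. The *sign* of a state at a puncture $q$ of the row is $(-1)^k\operatorname{sign}(g-q)$ in the first case and $(-1)^{k-1/2}s$ in the second.

For $s=\pm$, let $\mathcal T_s$ be the set of states not of the form $(-s,k)$. Order it first by height and then by the position of the gap, increasing for $s=+$ and decreasing for $s=-$. A sequence $(a_0,\dots,a_k)$ is a *chain* if
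$$a_0\le\dots\le a_k\le\Delta a_0$$
in some $\mathcal T_s$. Write $a\to b$ if $(a,b)$ is a chain.

Put $[a]=\{b:a\to b\}$, and declare $b\le c$ in $[a]$ if $(a,b,c)$ is a chain. Let $S(a,b)$ be the set of punctures at which the signs of $a$ and $b$ differ. The following facts are immediate.

- **(S1)** The poset $[a]$ is a total order, or two total orders glued at their ends $a$ and $\Delta a$. In particular it has meets.
- **(S2)** In $[a]$, we have $b\le c$ if and only if $S(a,b)\subseteq S(a,c)$. The elements between $b$ and $c$ are exactly the elements below $c$ in $[b]$.
- **(S3)** A sequence $(a_0,\dots,a_k)$ is a chain if and only if $a_1\le\dots\le a_k$ in $[a_0]$. This holds if and only if $(a_1,\dots,a_k,\Delta a_0)$ is a chain.
- **(S4)** Either all states of a chain have the same gap, or it is a chain in exactly one $\mathcal T_s$. We call the chain *constant* in the first case. In the second we call $s$ its *side*.

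### 3.2. Objects

The following definition is recursive in the dimension.

**Definition 3.1.** A *layer of objects*, or *stage*, is a frame together with a height $n\in\frac12+\mathbb Z$. An object $x$ of the stage consists of:

- a face $F_x$ of the frame;
- for each component of the slice at $F_x$, an object of that toric system, of level $n-\frac12$ or of level at least $n+\frac12$.

The rows through $F_x$ receive their states from these components. Every other row of the frame receives $(s,n)$, where $s$ is the side on which $F_x$ lies.

An *object of a toric system* is of one of two kinds.

- A chamber together with an integer $k$. It has *level* $k$, and gives each row the corresponding gap at height $k$.
- An object of a stage of height $n$ over the fan. It has level $n$.

An *elliptic object* is an object of a stage $(\mathscr S_\nu,n)$. It has slope $\nu$ and level $\theta=\nu+n-\frac12$. It is *plain* if all its rows of slope $\nu$ have height at most $n+\frac12$.

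We write $\lambda(x)$ for the level of $x$ and $\sigma_x$ for its signs. If $x$ is elliptic of level $\theta$ and $\xi_\nu(z)\in F_x$, then
$$\sigma_x(q)=\operatorname{sign}\xi_\theta(\ell_q(z))\quad\text{whenever the right side is nonzero.}\tag{3.1}$$
On a row of another slope $\nu'$, these signs are therefore those of a gap at height $\lceil\theta-\nu'\rceil$. We take this as the state of $x$ on that row.

Geometrically, (3.1) compares the punctures with a line through $\alpha(z)$. When such a line rotates counterclockwise about a point on side $s$ of a row, its states on that row increase in $\mathcal T_s$.

Objects are determined by their states. We define $\Delta$, chains, arrows and the posets $[x]$ row by row. Then (S2) and (S3) hold for objects. By (S2), the order of $[x]$ can be tested on the rows of any one slope.

In a stage of height $n$, all rows of the frame have height at least $n-\frac12$. For $n\in\frac12+\mathbb Z$ and an object $t$ of a toric system, we also have:

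- **(H1)** If $\lambda(t)\le n$, the forms of the rows of height greater than $n$ do not span.
- **(H2)** If $\lambda(t)>n$, all rows have height at least $n+\frac12$. If $\lambda(t)\ge n+1$, the forms of the rows of height $n+\frac12$ do not span.

An object of a slice is a tuple of objects of its components. The *star* of a face $G$ in a stage is the set of objects $x$ with $G\le F_x$. Restriction to the rows through $G$ identifies the star with the objects of the slice at $G$ whose components have level at least $n-\frac12$. Indeed, the components of level $n$ record the face $F_x$. We write $G\circ t$ for the object corresponding to $t$.

**Lemma 3.2.**
*(a) The signs of a toric object on the hyperplanes through a point form a chamber of that central arrangement.*
*(b) The restriction $x|_G$ of a toric or elliptic object to the rows through a face $G$ is an object of the slice at $G$. If $x$ is elliptic of another slope, it is a chamber.*

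*Proof.* (a) This is clear for chambers. For an object of a stage, induction gives a vector for each component. These lift to a single vector $u$. Use $(-1)^{n-1/2}v+\epsilon u$ with $v\in F_x$.

(b) Toric chambers restrict to chambers. Suppose next that $x$ and $G$ lie over the same frame. For a fan, take $v\in F_x$. For a shadow, let $v$ join a point of $G$ to a point of $F_x$.

A row through $G$ on which $v$ is nonzero has state $(\operatorname{sign}\alpha(v),n)$. The other rows through $G$ form a slice of the slice at $F_x$. By induction, $x$ restricts there to objects, of level $n-\frac12$ or at least $n+\frac12$. On each component of the slice at $G$, this describes an object.

Finally let $x$ have another slope. Choose $z$ projecting into both $G$ and $F_x$. Formula (3.1) determines the signs at the hyperplanes of the slice that miss $z$. Part (a) applies to those through $z$. Together they are the signs of a chamber adjacent to $z$. ∎

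We abbreviate $G\circ(x|_G)$ to $G\circ x$ when the stage is understood.

**Lemma 3.3.**
*(a) If $x\to y$, then $\lambda(x)\le\lambda(y)\le\lambda(x)+1$. If $x$ and $y$ lie over the same frame, then $F_x$ and $F_y$ are faces of a common chamber.*
*(b) Let $x,y$ be elliptic with $\lambda(x)\le\lambda(y)\le\lambda(x)+1$. Then $x\to y$ if and only if this holds on the rows of their two slopes. If the slopes differ, the condition on the rows of the slope of $x$ says that $x$ is plain, and likewise for $y$.*

*Proof.* The inequalities follow by comparing heights. In the elliptic case one uses the density of rational angles. No row has $F_x$ and $F_y$ on opposite sides, which gives the common chamber.

For (b), note that $a\to b$ always holds for two gap states whose heights differ by $0$ or $1$ in this order. It also holds whenever the height increases by $\frac12$. ∎

**Lemma 3.4.** *Let $A$ lie in a stage of height $n$, with all components of level $n+\frac12$. Let $B_1,B_2\in[A]$ have larger level than $A$. Then some $Z$ of larger level than $A$ satisfies $A\le Z\le B_1,B_2$.*

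*In the toric case $Z$ is a chamber of level $n+\frac12$. In the elliptic case $\lambda(Z)<\lambda(B_i)$.*

*Proof.* In the toric case, take $v\in F_A$ and a point $y$ projecting into the chamber $A|_{F_A}$. Let $Z$ be a chamber at $y-tv$ for large $t$. On the rows through $F_A$ its states are those of $A$. On the others they approach the states of $A$ from above, while those of the $B_i$ have height at least $n+\frac12$.

In the elliptic case, put $\theta=\lambda(A)$ and let $\nu$ be the slope of $A$. Choose $z$ with $\xi_\nu(z)\in F_A$ and with $\eta_\nu(z)$ in the chamber $A|_{F_A}$. At a rational level $\theta+\epsilon$ take $Z=F\circ A$, where $F$ is the face containing the projection of $z$.

Then $S(A,Z)$ consists of the $q$ for which $\ell_q(z)$ has direction strictly between $\theta$ and $\theta+\epsilon$. These punctures lie on rows of slope $\nu$ not through $F_A$, and they recede to infinity as $\epsilon\to0$.

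If $\lambda(B_i)<\theta+1$, formula (3.1) puts them in $S(A,B_i)$ for small $\epsilon$. If $\lambda(B_i)=\theta+1$, then $B_i$ agrees with $\Delta A$ on all but finitely many rows of slope $\nu$. On those finitely many rows, argue as in the toric case. ∎

## 4. Meets

**Theorem 4.1.** *For every toric or elliptic object $x$, any two elements of $[x]$ have a meet.*

We treat toric systems by induction on the dimension, starting from (S1), and then treat the elliptic case. So we may assume that meets exist in the slices of the frames under consideration.

Fix $B_1,B_2\in[x]$. Let $\mathcal L$ be the set of their common lower bounds, and let $\mathcal U$ be the set of upper bounds of $\mathcal L$ in $[x]$. We must show that $\mathcal L\cap\mathcal U$ is nonempty.

### 4.1. A single stage

Fix a stage of height $n$, and let $\mathcal L'$ be the part of $\mathcal L$ lying in it. If $E\in\mathcal L'$ and $G\le F_E$, put
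$$M_G=G\circ(B_1|_G\wedge B_2|_G).$$
By Lemmas 3.2 and 3.3, this is the greatest element of $\mathcal L$ in the star of $G$. Moreover $A|_G\le M_G|_G$ for every $A\in\mathcal L$.

We say that $E\in\mathcal L'$ *spans* the stage if the following holds: for every chamber $K\ge F_E$, each wall of $K$ has height greater than $n$ in some element of $\mathcal L'$.

**Lemma 4.2.**
*(a) Suppose $E$ spans the stage. Then both $B_i$ have larger level. Let $G$ lie in a common chamber with $F_E$, and let $t\in[x|_G]$ be above $A|_G$ for all $A\in\mathcal L$. Then all components of $t$ have level greater than $n$.*
*(b) Suppose no element spans the stage. Then for each $E\in\mathcal L'$, the set $\{A\in\mathcal L':A\ge E\}$ has a greatest element.*

*Proof.* (a) Suppose $B_i$ lies in the stage. Choose a chamber containing $F_E$ and $F_{B_i}$, and a vertex $u$ of $F_{B_i}$. Then $r_u$ has height $n$ in $B_i$, a contradiction. The second assertion follows from Lemma 2.3 and (H1).

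(b) For $E\le A$ in $\mathcal L'$, the object $F_A\circ E$ lies between $E$ and $A$. It belongs to the stars of both $F_A$ and $F_E$.

First let $E$ be the greatest element of $\mathcal L$ in the star of $F_E$. For $A\ge E$ we then have $F_A\circ E=E$, so $F_A\le F_E$. An absorbing component of $A$ contains a row of height at least $n$, so it has level greater than $n$. Since $E$ does not span, Lemma 2.4 and (H2) give a vertex $u$ common to all these $F_A$. Then $M_u$ is the required element.

In general, we use induction on the number of rows of height $n-\frac12$ in $E$. Put $E^*=M_{F_E}$, to which the first case applies. It suffices to show that each $A\ge E$ has a common upper bound with $E^*$ in $\mathcal L'$.

Put $E'=F_A\circ E$, so that $E'\le A$ and $E'\le E^*$. If $E'=E$, then $A$ and $E^*$ both lie in the star of $F_A$, and $M_{F_A}$ is a common upper bound. Otherwise $E'$ has fewer rows of height $n-\frac12$, and induction applies. ∎

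Now suppose that the level of the stage lies strictly between $\lambda(x)$ and $\lambda(x)+1$, and that $\mathcal L'$ is nonempty. In the toric case, assume also that $x$ is a chamber. Let $P$ be the union of the faces $F$ with $F\circ x\in\mathcal L$.

**Lemma 4.3.** *The set $P$ is convex, after adding the origin in the case of a fan. If $P$ is connected and no element spans the stage, then $\mathcal L'$ has a greatest element.*

*Proof.* We have $F\circ x\le B_i$ exactly when, for each row not through $F$, the state $(s,n)$ is below that of $B_i$. So $P$ is an intersection of closed half-spaces.

Each $A\in\mathcal L'$ is above $F_A\circ x$, and $F\le F'$ in $P$ implies $F\circ x\le F'\circ x$. Thus the comparability graph of $\mathcal L'$ is connected. Comparable elements have the same greatest element above them, by Lemma 4.2(b). ∎

### 4.2. The toric case when $x$ is a chamber

Let $x=(C,0)$. The possible levels are $0$, $\frac12$ and $1$. By Lemma 3.2(a), the sets $S(x,A)$ and $S(A,\Delta x)$ are closed for every $A\in[x]$.

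*Suppose $\mathcal L$ has an element of level $1$.* Then $R=\bigcap_{A\in\mathcal L}S(A,\Delta x)$ is closed and finite. The object $(D,1)$ belongs to $\mathcal U$ exactly when $D\in\mathcal X(R)$. By Lemma 2.5 there is a least such object. It is below both $B_i$, which have level $1$, so it is their meet.

*Suppose $\mathcal L$ has no element of level $1$.* Its elements of level $0$ form $\mathcal X(R)$, where $R=S(x,B_1)\cap S(x,B_2)$. An element of level $\frac12$ is above some $w\circ x$, with $w$ a ray, and hence above infinitely many chambers. So if $\mathcal X(R)$ has a maximal element, Lemma 2.5 shows that it is the meet.

Otherwise, for each $A\in\mathcal X(R)$, the chambers of $\mathcal X(R)$ above $A$ fill an unbounded polyhedron. Its recession cone contains a ray $w$ of the fan, and $A\le w\circ A\in\mathcal L$. It therefore remains to show that the part of $\mathcal L$ of level $\frac12$ has a greatest element.

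No element spans this stage, since Lemmas 4.2(a) and 3.4 would then give an element of level $1$. By Lemma 4.3 we are done, unless $P\cup\{0\}$ is a line $\mathbb Rw$.

In that case all hyperplanes in $S(B_i,\Delta x)$ are parallel to $w$. Let $R_w$ be the closed set of all hyperplanes parallel to $w$. Let $G$ be the face of $C$ cut out by its walls in $R_w$, and let $D$ be the chamber opposite to $C$ at $G$. The walls of $D$ not containing $G$ meet $G$ in its facets, so they are not parallel to $w$. Hence $D$ is maximal in $\mathcal X(R_w)$, and so it is the greatest element.

If $B_i$ had level $\frac12$, then $\mathcal X(S(B_i,\Delta x))$ would be infinite, which is now impossible. So $B_i=(D_i,1)$ with $D_i\le D$. This gives $(D,1)\in\mathcal L$, a contradiction.

### 4.3. The two ends

For the rest of this section, $x$ lies in a stage of height $n$, called the *bottom*. The stage of $\Delta x$, of height $n+1$, is the *top*. In this subsection, "row" means a row of their common frame.

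If $\mathcal L$ lies in the bottom and no element spans it, Lemma 4.2(b) with $E=x$ gives the meet. So we assume:

$(*)$ Either $\mathcal L$ has an element outside the bottom, or some element spans the bottom.

Then neither $B_i$ lies in the bottom.

**Lemma 4.4.** *Suppose both $B_i$ lie in the top and have no meet. Then there is $E\in\mathcal U$ in the top with the following property: for every chamber $K\ge F_E$, each wall of $K$ has height $n+\frac12$ in some element of $\mathcal U$.*

*Proof.* Let $\mathcal U'$ be the part of $\mathcal U$ in the top. Suppose $B,B'\in\mathcal U'$ lie in the star of a face $G$. By $(*)$ and Lemma 4.2(a), all components of $B|_G\wedge B'|_G$ have level at least $n+\frac12$. So $G\circ(B|_G\wedge B'|_G)$ is a common lower bound in $\mathcal U'$.

Assume that no $E$ has the stated property. We show that any $B,B'\in\mathcal U'$ below some $E\in\mathcal U'$ have a common lower bound in $\mathcal U'$. Taking $E=\Delta x$ then gives a meet of $B_1$ and $B_2$.

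We use induction on the number of rows of height greater than $n+1$ in $E$. Put $E_1=F_B\circ E$ and $E_2=F_{B'}\circ E$. Then $B\le E_1\le E$ and $B'\le E_2\le E$, and both $E_i$ lie in the star of $F_E$.

Suppose $E_1=E_2=E$. Then $F_B,F_{B'}\le F_E$. An absorbing component of $B$ or $B'$ contains a row of height at most $n+1$, so it has level $n+\frac12$. By our assumption and Lemma 2.4, $F_B$ and $F_{B'}$ have a common vertex, and we are done.

Otherwise, say $E_1\neq E$. Choose $E_0\le E_1,E_2$ in $\mathcal U'$ and in the star of $F_E$. Both $E_1$ and $E_0$ have fewer rows of height greater than $n+1$ than $E$ has. By induction, $B$ and $E_0$ have a common lower bound in $\mathcal U'$.

So do $B'$ and $E_0$. This follows by induction if $E_2\ne E$. If $E_2=E$, it holds because both lie in the star of $F_{B'}$. Finally, apply induction to these two lower bounds, which lie below $E_0$. ∎

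We may now assume:

$(**)$ In every $A\in\mathcal L$, all rows have height at most $n+\frac12$.

This is clear if some $B_i$ lies in neither end. Otherwise take $E$ as in Lemma 4.4. Only elements $A$ in the two ends need checking. Choose a chamber $K$ containing $F_A$ and $F_E$.

If $A$ lies in the top, some wall of $K$ has height $n+1$ in $A$. If $A$ lies in the bottom and has a component of level at least $n+1$, then some wall has height at least $n+1$, by (H2) and Lemma 2.3. Both contradict the choice of $E$.

In particular, $\mathcal L$ does not meet the top.

### 4.4. End of the toric case

The set $\mathcal L$ contains a chamber of level $n+\frac12$. This follows from $(*)$ and $(**)$, using Lemmas 4.2(a) and 3.4 if some element spans the bottom.

Consequently, for each $A\in\mathcal L$ in the bottom, all components of $M_{F_A}$ have level $n+\frac12$. By Lemma 3.4, $A$ is below a chamber in $\mathcal L$. By §4.2 and (S2), each chamber in $\mathcal L$ has a greatest element of $\mathcal L$ above it.

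It remains to compare these greatest elements. Fix a chamber $Z\in\mathcal L$ above $M_{F_x}$. For any chamber $A\in\mathcal L$, the object $F_x\circ A$ is below both $A$ and $Z$. By Lemma 3.4, $A$ and $Z$ have a common lower bound in $\mathcal L$ that is a chamber. So they have the same greatest element above them. This proves the toric case.

### 4.5. End of the elliptic case

Put $\theta_0=\lambda(x)$. By $(**)$ and Lemma 3.3, all elements of $\mathcal L$ are plain and have level in $[\theta_0,\theta_0+1)$.

**Step 1.** *If an element spans a stage, then $\mathcal L$ has an element of larger level. If $\mathcal L$ has an element of level larger than $\lambda(A)$, where $A\in\mathcal L$, then it has one above $A$.*

Let $A$ be the spanning element in the first case. In both cases the $B_i$ have larger level than $A$. All components of $M_{F_A}$ have level above the height of the stage, by Lemma 4.2(a) or by restricting the element of larger level. Since $M_{F_A}$ is plain, Lemma 3.4 applies to it.

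**Step 2.** *If $A\in\mathcal L$ and $\lambda(A)>\theta_0$, then the levels of the elements of $\mathcal L$ above $A$ have a maximum.*

All these elements have the same signs as $A$ on
$$\Sigma=S(x,A)\cup S(B_1,\Delta x)\cup S(B_2,\Delta x).$$
Call $(\theta,p)\in\mathbb R\times V$ *feasible* if
$$\sigma_A(q)\,\bigl(\alpha(p)-\xi_\theta(q)\bigr)\ge0\qquad\text{for all }q\in\Sigma .$$
By (3.1), each element of $\mathcal L$ above $A$ gives a feasible pair.

Conversely, let $(\theta,p)$ be feasible, with $\theta$ rational and $\lambda(A)<\theta<\theta_0+1$. Let $F$ be the face determined by $p$. Then $F\circ A$ is a plain object of level $\theta$ that agrees with $A$ on $\Sigma$. So it lies in $\mathcal L$ and is above $A$.

Let $\theta_1$ be the supremum of the levels in question. We may assume $\theta_1>\lambda(A)$. For each $\alpha$, the set $S(x,A)$ contains punctures of both signs, so the feasible $p$ are bounded. Hence there are elements $A_j\ge A$ of $\mathcal L$ whose feasible pairs converge to a feasible pair $(\theta_1,p)$. It suffices to show that $\theta_1$ is rational and less than $\theta_0+1$.

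Suppose $\theta_1=\theta_0+1$. Then both $B_i$ lie in the top. Choose a chamber as in Lemma 4.4, and a wall $r$ of it that misses the limiting position. The gaps of the $A_j$ on $r$ tend to infinity. But they lie between the state of $A$ and the state of some element of $\mathcal U$, both of height $n+\frac12$. This is impossible.

Suppose $\theta_1$ is irrational. Then $\lambda(A)<\theta_1<\lambda(B_i)$. By (3.1), distant punctures with direction near $\theta_1$ do not belong to $\Sigma$. So near $(\theta_1,p)$, feasibility is expressed by finitely many rational linear inequalities in $(\xi_\theta,p)$.

These inequalities define a cone whose projection to the plane of functionals $\xi$ is rational. The irrational functional $\xi_{\theta_1}$ therefore lies in the interior of the projection. By convexity there are feasible pairs near $(\theta_1,p)$ with rational $\theta>\theta_1$, a contradiction.

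**Conclusion.** By $(*)$ and Steps 1 and 2, the levels in $\mathcal L$ have a maximum $\mu>\theta_0$. Every element of $\mathcal L$ is below one of level $\mu$, and no element spans that stage. The set $P$ of Lemma 4.3 is convex in $V$, hence connected. So $\mathcal L$ has a greatest element, and Theorem 4.1 is proved. ∎

## 5. Asphericity

Let $N$ be the complex with one $k$-simplex for each chain of $k+1$ distinct elliptic objects. By Theorem 4.1 and the Appendix, its components are aspherical. We now compare $N$ with $M$.

Let $\tau$ be a chain and $\nu$ a slope. Let $P_\nu(\tau)\subseteq V$ be the open convex set of points lying strictly on the side of $\tau$, for every row of slope $\nu$ on which $\tau$ has a side.

Let $T_\nu(\tau)\subseteq M$ be the open set of those $z$ such that:

- $\xi_\nu(z)\in P_\nu(\tau)$;
- whenever $\alpha(z)$ lies on a row of slope $\nu$, it lies in the constant gap of $\tau$ on that row.

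These sets decrease when $\tau$ grows. They are unchanged by the cyclic rotation in (S3).

The map $T_\nu(\tau)\to P_\nu(\tau)$ has convex fibres, which are nonempty by Lemma 3.2(b). So $T_\nu(\tau)$ is contractible as soon as $P_\nu(\tau)$ is nonempty.

**Lemma 5.1.** *The set $P_\nu(\tau)$ is nonempty if $\tau$ contains an object of slope $\nu$, or if all objects of $\tau$ are plain.*

*Proof.* We first show that a chain in a toric system admits a vector $y$ such that $\alpha(y)$ has the sign of the side, on every row with a side.

If some object of the chain has a face $F$, take $y=tv+y'$. Here $v\in F$, the number $t$ is large, and $y'$ is obtained by induction in the slice at $F$. Otherwise, after a cyclic rotation, the chain consists of chambers of a single level. Let $y$ join the first to the last.

It is therefore enough to find a point $p$ that lies on the correct side of every row not through $p$. We can then perturb $p$ by the vector $y$ for the slice at $p$. If $\tau$ contains an object of slope $\nu$, any point of its face will do.

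Otherwise, extend $\tau$ periodically by $\Delta$. Let $u<u'$ be consecutive with $\lambda(u)<\nu<\lambda(u')$.

Suppose $u$ and $u'$ have the same slope, and let $n$ be the height of the stage of $u$. Replace the components of $u$ of level $n-\frac12$ by the restrictions of $u'$. Lemma 3.4 then gives an object of intermediate level between $u$ and $u'$. Insert it into $\tau$. So we may assume that $u$ and $u'$ have different slopes.

Choose $z$ projecting into both $F_u$ and $F_{u'}$, and put $p=\xi_\nu(z)$. Consider a row not through $p$. If the gaps of $u$ and $u'$ on it agree, then $\tau$ is constant there. If they differ, the lines of $u$ and $u'$ are related by a rotation about $\alpha(z)$. So the side of $\tau$ is the side of $p$. ∎

Suppose we attach contractible subsets of $M$ to the simplices of a complex, decreasing as the simplex grows. Through its homotopy colimit, such a family determines a homotopy class of maps from the complex to $M$. A smaller family of the same kind determines the same class.

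Let $N_\nu\subset N$ consist of the chains all of whose objects have slope $\nu$. Let $N^{\rm pl}$ consist of the chains of plain objects. By Lemma 3.3, $N$ is the union of $N^{\rm pl}$ and the pairwise disjoint subcomplexes $N_\nu$. By Lemma 5.1, the family $T_\nu$ determines maps on both $N_\nu$ and $N^{\rm pl}$.

**Lemma 5.2.** *For slopes $\nu\neq\theta$, the families $T_\nu$ and $T_\theta$ determine homotopic maps on $N_\nu\cap N^{\rm pl}$.*

*Proof.* Let $\tau$ be a simplex of $N_\nu\cap N^{\rm pl}$. Let $u<u'$ be consecutive in its periodic extension, with $\lambda(u)<\theta<\lambda(u')$. For a face $F\subseteq P_\theta(\tau)$ of $\mathscr S_\theta$, put
$$y_F^-=F\circ u,\qquad y_F^+=F\circ u'$$
at level $\theta$. On the rows through $F$, both have the constant gaps of $\tau$, at consecutive heights. Testing on the rows of slope $\theta$ gives $u\le y_F^-\le y_F^+\le u'$.

Let $\tau_F$ be the chain obtained by inserting these two objects, and put
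$$T(\tau)=\{z:\ \xi_\theta(z)\in F\subseteq P_\theta(\tau)\text{ and }\xi_\nu(z)\in P_\nu(\tau_F)\text{ for some face }F\}.$$
These sets decrease when $\tau$ grows.

If $F\le F'$, the objects $y_{F'}^\pm$ lie between $y_F^-$ and $y_F^+$. So $P_\nu(\tau_F)\subseteq P_\nu(\tau_{F'})$, and $T(\tau)$ is open. Its fibres over $P_\theta(\tau)$ are convex, and nonempty by Lemma 5.1. Hence $T(\tau)$ is contractible.

It remains to check that $T(\tau)\subseteq T_\nu(\tau)\cap T_\theta(\tau)$. Let $z\in T(\tau)$. Note that $y_F^-$ and $y_F^+$ have opposite signs exactly at the punctures on the rows through $F$.

Suppose $\alpha(z)$ lies on a row of slope $\nu$. Then $\tau_F$ is constant there, so $y_F^-$ and $y_F^+$ have the same gap on it. Thus $\alpha(z)$ is not a puncture, and by (3.1) it lies in that gap.

Suppose $\alpha(z)$ lies on a row $r$ of slope $\theta$, and let $q$ be a puncture of $r$. At $q$, the passage from $y_F^-$ to $y_F^+$ is that of a line rotating about a point of the constant gap of $r$. So on the row of slope $\nu$ through $q$, the chain $\tau_F$ has the side on which that gap lies. Hence $\alpha(z)$ is on the same side of $q$ as the gap. This holds for every $q$, so $\alpha(z)$ lies in the gap. ∎

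**Proof of Theorem 1.1.** Fix a slope $\nu_0$. Let $\mathcal K$ be the set of objects $F\circ(C,0)$ of level $\nu_0$, where $C$ is a chamber of the slice at $F$. Declare $(F,C)\le(F',C')$ if $F\le F'$ and $C$ restricts to $C'$. Chains in this poset are simplices of $N_{\nu_0}$.

Each $z\in M$ determines an element $x(z)\in\mathcal K$, namely the face of $\xi_{\nu_0}(z)$ and the chamber of $\eta_{\nu_0}(z)$. For $x\in\mathcal K$ we have
$$T_{\nu_0}(x)=\{z: x\le x(z)\}.$$
The set attached to a chain in $\mathcal K$ is the set attached to its largest element. These open sets cover $M$, and their finite intersections are unions of members of the cover. For such a cover, the homotopy colimit maps to $M$ by a weak equivalence [DI, §4]. So $T_{\nu_0}$ determines a weak equivalence $|\mathcal K|\to M$.

Let $f\colon S^k\to|\mathcal K|$ with $k\ge2$. Since $N$ is aspherical, $f$ is null-homotopic in a finite subcomplex $N'$. Choose a slope $\theta$ that does not occur in $N'$.

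Map $N'\cap N^{\rm pl}$ to $M$ using $T_\theta$, and map each $N'\cap N_\nu$ using $T_\nu$. By Lemma 5.2 and homotopy extension, these maps can be made to agree on the overlaps. We obtain a map $N'\to M$ whose restriction to $N'\cap|\mathcal K|$ is homotopic to the weak equivalence above. Hence $f$ becomes null-homotopic in $M$, and $\pi_k(M)=0$. ∎

## 6. Example: the Coxeter case

**Proposition 6.1.** *Suppose that, for some Euclidean structure on $V$, the lifted arrangement is invariant under the unitary reflections of order two in its hyperplanes. Then the elliptic arrangement is simplicial. Moreover, the restriction of any simplicial elliptic arrangement to a layer is simplicial.*

*Proof.* Each shadow and each slice is invariant under the real reflections in its own hyperplanes. It is locally finite and has infinitely many hyperplanes in each of its directions. So it is a product of irreducible affine Coxeter arrangements, whose chambers are simplices.

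A layer lifts to a flat $X$ of the lifted arrangement. The shadows of the restriction are the restrictions of the shadows to the flats $\xi_\nu(X)$. Its slices are restrictions of slices to the flats $\eta_\nu(X)$. Restriction respects products, and faces of simplices are simplices. ∎

Together with Theorem 1.1, this proves Corollary 1.3. The argument also allows different orbits of roots to have different, commensurable, period lattices, as in the twisted elliptic root systems.

The last example shows that a hypothesis beyond simpliciality of the associated toric arrangement is needed.

**Example 6.2.** Write $\Lambda=\langle1,\omega\rangle$ and $e=1+\omega$. In $\mathbb E^2$ consider the seven hypersurfaces
$$3z_1\in\{0,\tfrac e2\},\qquad 3z_2\in\{0,\tfrac e2\},\qquad 2(z_1+z_2)\in\{0,\tfrac e3,\tfrac{2e}3\}.$$
They are of the kind considered in [DP]. The associated toric arrangement lifts to the triangular tiling $x_1,x_2,x_1+x_2\in\frac16\mathbb Z$, which is simplicial.

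In the coordinates $w=6z$, the lifted elliptic arrangement is
$$w_1,\,w_2\in2\Lambda+\mathbb Ze,\qquad w_1+w_2\in3\Lambda+\mathbb Ze .$$
The real triangle $w_1\le-2$, $w_2\le0$, $w_1+w_2\ge-3$ meets only the three lines that bound it.

The complement of these three lines has $\pi_2\ne0$ [Ha]. Any sphere in it can be pushed into an arbitrarily small neighbourhood of the triangle, by shrinking the imaginary parts and the negative barycentric coordinates. An essential sphere pushed in this way lies in $M$ and is essential there. So the elliptic complement is not aspherical.

## Appendix. Garside categories

We use the following results from [DDGKM, Chapters V and VI].

Let $S$ be a left-associative, left-cancellative germ without nontrivial invertible elements. Suppose that for any consecutive $s,t\in S$, the set of left divisors $u$ of $t$ for which $su$ is defined has a greatest element. Then $S$ embeds, with its partial product, as a Garside family in the category $\mathcal C$ that it presents. This category is left-cancellative, and its elements have normal decompositions.

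Suppose moreover that $\mathcal C$ is cancellative and that $S$ consists of the divisors of a Garside map $\Delta$. Then $\mathcal C$ embeds in its groupoid of fractions. The product of the first $r$ terms of the normal decomposition of $g$ is the greatest common left divisor of $g$ and $\Delta^r$.

**Proposition A.1.** *The components of $N$ are aspherical.*

*Proof.* The arrows $x\to y$ form a germ, in which $(x\to y)(y\to z)$ is defined when $(x,y,z)$ is a chain. By (S2) and (S3) it is associative and cancellative, and it has no nontrivial invertible elements. For $s=(x\to y)$ and $t=(y\to z)$, the required greatest element is the meet of $z$ and $\Delta x$ in $[y]$. It exists by Theorem 4.1.

Write $\Delta_x$ for the arrow $x\to\Delta x$. Every arrow from $x$ left-divides $\Delta_x$, and every arrow into $\Delta x$ right-divides it. For $g\colon x\to y$ in $\mathcal C$ we have $g\,\Delta_y=\Delta_x\,\Delta(g)$. Hence left cancellation implies right cancellation, and $\Delta$ is a Garside map.

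Fix an object. Order the morphisms of the groupoid starting from it by $g\le h$ if $g^{-1}h\in\mathcal C$. The universal cover of the corresponding component of $N$ has these morphisms as vertices. Its simplices are the sequences
$$g_0<\dots<g_k\le g_0\Delta .$$
Prefixing copies of $\Delta$ to a normal decomposition keeps it normal. So the meets $g\wedge\Delta^r$ exist in the whole poset.

We now follow the method of Bestvina and of Charney, Meier and Whittlesey [CMW]. Let $X_r$ be the full subcomplex on the interval $[1,\Delta^r]$, and put $\rho(g)=g\wedge\Delta^{r-1}$. For a simplex of $X_r$ we have
$$g_k\le g_0\Delta\wedge\Delta^r=\rho(g_0)\Delta .$$
So each sequence $\rho(g_0)\le\dots\le\rho(g_i)\le g_i\le\dots\le g_k$ spans a simplex. These prisms deform $X_r$ onto $X_{r-1}$, and hence $X_r$ is contractible. Every finite subcomplex lies in a complex of this form, based at some $\Delta^{-j}$. So the universal cover is contractible. ∎
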